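\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Regular complexes:\\ spectrum, girth and Friedman's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectrum of the $k$-regular $d$-dimensional arboreal complex, computed by
Parzanchevski and Rosenthal, limits the expansion of every $k$-regular complex
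of large girth. We show that this limit is attained asymptotically in every
dimension and every degree: there are $k$-regular simplicial complexes with a
complete skeleton whose nontrivial spectrum converges to the arboreal one, and
whose links all have the same property. In particular, degree $d+2$ suffices for
a spectral gap.

We also prove a high-dimensional analogue of Friedman's theorem. For $k>100d^3$,
the nontrivial spectrum of the union of $k$ independent, uniformly random Steiner
systems converges to the arboreal spectrum. All we use about the distribution of
the systems is its invariance under permutations of the vertices.
\end{abstract}

\tableofcontents

\section{Introduction}

The spectrum of the $k$-regular tree governs that of large $k$-regular graphs in
two ways. By the Alon-Boppana theorem, their spectral gap cannot be much larger
than that of the tree. By Friedman's theorem \cite{Fri08}, conjectured by Alon
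\cite{Alo86}, for most of them it is not much smaller either.

Parzanchevski and Rosenthal \cite{PR17} took up the first of these statements in
higher dimension. They introduced the \emph{arboreal complex} $T_k^d$, a
$d$-dimensional counterpart of the regular tree, determined its spectrum, and
proved Alon-Boppana type theorems for complexes converging to it. The present
paper proves the converse statement. We show that in every dimension and degree
there are finite complexes with essentially no nontrivial eigenvalues outside the
spectrum of $T_k^d$, and that random complexes have this property once $k$ is
large in terms of $d$.

The expansion of random regular complexes was asked about in \cite{Par17}.
Following Keevash's proof of the existence of designs \cite{Kee14}, Lubotzky,
Luria and Rosenthal \cite{LLR19} introduced a model for them, the union of $k$
random Steiner systems. Rosenthal and Tenenbaum \cite{RT20} proved that these
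complexes converge locally to $T_k^d$, which locates all but a vanishing fraction
of the eigenvalues. The extreme eigenvalues have so far been bounded by Garland's
method \cite{Gar73,GW16}, with Friedman's theorem applied in the links. This gives
$2d\sqrt{k-1}$ where the arboreal complex predicts about $2\sqrt{d(k-1)}$, and it
yields a spectral gap for $k>4d^2+d+2$ \cite{RT20}. The sharp constant $2\sqrt d$
is known for Linial-Meshulam complexes whose degrees grow faster than $\log n$
\cite{KR17,LR22}, and the case of Steiner complexes is raised in
\cite[\S6]{LR22}. Friedman's theorem is also known for random biregular graphs
and regular hypergraphs \cite{BDH22,DZ21}. These lack the main feature of our
setting, namely that about $n^d$ cells must fit together on only $n$ vertices.

We first describe the two-dimensional case in \S\ref{sub:example}. The general
results and the plan of the proof appear in \S\ref{sub:summary}.

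\subsection{Example - Steiner triple systems}\label{sub:example}

The union of $k$ random perfect matchings on $n$ vertices is a $k$-regular graph.
Friedman's theorem says that, apart from the trivial zero, the eigenvalues of its
Laplacian lie within $o(1)$ of $[k-2\sqrt{k-1},\,k+2\sqrt{k-1}]$.

In dimension two, a perfect matching is replaced by a \emph{Steiner triple
system}: a set of triangles which covers each edge of the complete graph exactly
once. A union of $k$ disjoint systems is a $k$-regular triangle complex. Its
Laplacian acts on antisymmetric functions on the edges, and the nontrivial
eigenvalues are those obtained on cycles. For $k\geq3$ the spectrum of $T_k^2$ is
the interval
\[
\left[k+1-2\sqrt{2(k-1)},\;k+1+2\sqrt{2(k-1)}\right],
\]
and our results read as follows.
\begin{enumerate}
\item For every $k\geq3$ there are arbitrarily large unions of $k$ disjoint
Steiner triple systems whose nontrivial eigenvalues lie within $o(1)$ of this
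interval, and whose vertex links are almost Ramanujan graphs. For $k=4$ the
spectral gap tends to $5-2\sqrt6$. Garland's bound $k-4\sqrt{k-1}$ is positive
only for $k\geq15$.
\item For $k>800$, take any $k$ Steiner triple systems on $n$ vertices, and
relabel each by an independent random permutation. With probability tending to
one, the nontrivial eigenvalues of their union lie within $o(1)$ of the interval.
\end{enumerate}

\subsection{Summary of results}\label{sub:summary}

Let $\Sigma_{d,k}$ be the spectrum of the upper Laplacian of $T_k^d$. It consists
of the interval $[(\sqrt{k-1}-\sqrt d)^2,(\sqrt{k-1}+\sqrt d)^2]$, together with
an isolated zero when $k\leq d$. Our first result is the following (Theorem
\ref{thm:exist}).

\begin{thm*}
For all $d,k\geq2$ there is a sequence of $k$-regular $d$-dimensional simplicial
complexes, with complete skeletons and girth tending to infinity, whose nontrivial
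spectra converge to $\Sigma_{d,k}$. For each $1\leq e<d$, the nontrivial spectra of
all their $e$-dimensional links converge to $\Sigma_{e,k}$.
\end{thm*}

The second one concerns the random models of \cite{LLR19,RT20} (Theorem
\ref{thm:random}).

\begin{thm*}
Let $d\geq2$ and $k>100d^3$. Take $k$ independent random Steiner systems, each with
a permutation invariant distribution. Then the nontrivial spectrum of their union
converges in probability to $\Sigma_{d,k}$.
\end{thm*}

This holds whether or not repeated cells are counted with multiplicity. If they
are, the order $d^3$ cannot be improved (Proposition \ref{prop:outlier}).

As in Bordenave's proof of Friedman's theorem \cite{Bor20}, we bound a logarithmic
power of a centered non-backtracking operator by the trace method of F\"uredi and
Koml\'os \cite{FK81}. The reduction is carried out in \S\ref{sec:complexes}. In a
graph, every new edge which leads a walk back to an old vertex costs a factor of
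about $1/n$, and the trace method rests on this. In a Steiner system it fails,
since some cells may force others. For example, in the system of zero-sum
quadruples in $\mathbb{F}_2^r$, the cells $abcd$ and $cdef$ force $abef$.

In \S\ref{sec:self-avoiding} we get around this without classifying such
relations. We show that the vertex set of a typical closed walk supports only
polylogarithmically many self-avoiding paths, however many cells it spans (Lemma
\ref{lem:few-paths}). This leads to a sharp bound on the matrix of self-avoiding
walks, an object used for graphs by Massouli\'e \cite{Mas14}. In
\S\ref{sec:tangles} we bound the walks which keep intersecting themselves, and
combine the two bounds by an induction on the length. Small degrees require two
further ingredients: Steiner systems with a mixing property, and a local
modification which destroys all short cycles.

\section{Steiner complexes}\label{sec:complexes}

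Throughout, $d\geq1$ and $k\geq2$ are fixed, the vertex set $V$ has size $n$, and
\[
\rho=\sqrt{d(k-1)},\qquad p=\frac1{n-d}.
\]
We call the subsets of $V$ of size $d$ \emph{faces}, and those of size $d+1$
\emph{cells}. Asymptotic notation refers to $n\to\infty$, and implied constants
may depend on all fixed parameters. An event holds \emph{a.a.s.} if its
probability tends to one.

\subsection{Laplacians and the arboreal spectrum}

A $d$-complex with a complete $(d-1)$-skeleton is determined by its collection $X$
of cells. It is \emph{$k$-regular} if each face lies in $k$ cells of $X$. Its
\emph{incidence graph} is the bipartite graph of inclusions between faces and
cells of $X$, and its \emph{girth} is the least number of cells on a cycle of
this graph. For $Y\subset V$ with $|Y|=d-e$, the \emph{link}
$\{\tau\setminus Y: Y\subset\tau\in X\}$ is an $e$-complex on $V\setminus Y$.

Fix an orientation of each face, and let $\Omega$ be the space of real
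$(d-1)$-forms, with the faces as an orthonormal basis. The \emph{upper Laplacian}
of a set or multiset of cells $X$ is
\[
\Delta_X=\sum_{\tau\in X}(\partial\tau)(\partial\tau)^{T}.
\]
Its image lies in the space of cycles $Z=\ker\partial_{d-1}$, which has dimension
$\binom{n-1}{d}$. The \emph{nontrivial spectrum} is
$\Spec_0X=\Spec(\Delta_X|_Z)$, and its minimum is the \emph{spectral gap}. The
Laplacian $\Delta_{\mathrm{all}}$ of the complete complex acts on $Z$ as
multiplication by $n$.

The arboreal complex $T_k^d$ is built from one cell by repeatedly attaching new
cells, each with a new vertex, until all faces have degree $k$. Its incidence graph
is a tree. By \cite[Theorem 3.3]{PR17} its spectrum, in our normalization, is
\[
\Sigma_{d,k}=\begin{cases}I_{d,k}\cup\{0\} & k\leq d\\ I_{d,k} & k>d,\end{cases}
\qquad I_{d,k}=[\,k+d-1-2\rho,\;k+d-1+2\rho\,].
\]

For $m>d$, an \emph{$m$-design} is a family of $m$-subsets of $V$, called
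\emph{blocks}, such that each face lies in exactly one block. A \emph{Steiner
system} is a $(d+1)$-design, and a \emph{partial} Steiner system is a set of cells
covering each face at most once. By Keevash's theorem \cite{Kee14}, for all $m>d$
there are $m$-designs on $n$ vertices for infinitely many $n$. In the following,
convergence of sets is in the Hausdorff distance.

\begin{thm}\label{thm:exist}
Let $d,k\geq2$. There is a sequence $X_s$ of $k$-regular $d$-dimensional simplicial
complexes with a complete skeleton, whose size and girth tend to infinity, such
that $\Spec_0X_s\to\Sigma_{d,k}$. Moreover, for $1\leq e<d$ the nontrivial spectra
of the $e$-dimensional links of $X_s$ converge to $\Sigma_{e,k}$, uniformly over
the links.
\end{thm}

\begin{thm}\label{thm:random}
Let $d\geq2$ and $k>100d^3$. Let $S_1,\ldots,S_k$ be independent random Steiner
systems on $V$, whose distributions are invariant under permutations of $V$. Let
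$X$ be their union, taken either as a set or as a multiset. Then
$\Spec_0X\to\Sigma_{d,k}$ in probability.
\end{thm}

The proofs are completed in \S\ref{sub:proofs}. That every point of $\Sigma_{d,k}$
is approached is the Alon-Boppana direction, which is in essence contained in
\cite[\S3.5]{PR17}. We need it in the following form.

\begin{lem}\label{lem:AB}
For every $\varepsilon>0$ there is $r$ such that the following holds for large $n$.
If $X$ has degrees at most $k$, and the ball of radius $r$ around some face in its
incidence graph is the same as in $T_k^d$, then each point of $\Sigma_{d,k}$ is
within $\varepsilon$ of $\Spec_0X$.
\end{lem}

\begin{proof}
On a tree, any two choices of incidence signs differ by a change of orientations.
Thus finitely supported approximate eigenforms of $T_k^d$ can be copied to $X$.
Apply this to a finite $\frac\varepsilon2$-dense set of nonzero points of
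$I_{d,k}$, and note that nonzero eigenvalues are nontrivial. If $k\leq d$, then $X$
has at most $\frac{d}{d+1}\binom nd<\dim Z$ cells, so that $0\in\Spec_0X$.
\end{proof}

\begin{rems*}\leavevmode
\begin{enumerate}
\item For $k\geq d+2$ the spectral gap in Theorem \ref{thm:exist} tends to
$(\sqrt{k-1}-\sqrt d)^2>0$. By Lemma \ref{lem:AB}, both this value and the degree
$d+2$ are optimal for complexes whose girth tends to infinity.
\item The Ramanujan complexes of \cite{LSV05} are modelled on affine buildings.
They have bounded girth and a different spectrum, whose gap can exceed the
arboreal one (see \cite{GP19,LLR18}).
\end{enumerate}
\end{rems*}

\subsection{Walks and the non-backtracking operator}\label{sub:NB}

Let $S'=(S'_1,\ldots,S'_k)$ be partial Steiner systems, and $X$ their union as a
multiset. We refer to $1,\ldots,k$ as \emph{colors}. Put
\[
A_i=\Id-\Delta_{S'_i},\qquad
\overline A_i=A_i-p\left((n-d)\Id-\Delta_{\mathrm{all}}\right).
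\]
If $\sigma\cup\sigma'$ is a cell $\tau$, then
$\overline A_i(\sigma,\sigma')=\pm(\one_{\tau\in S'_i}-p)$, with a sign which
depends only on $\sigma,\sigma'$. If no cell of $S'_i$ contains $\sigma$, then
$\overline A_i(\sigma,\sigma)=1$. All other entries vanish. The \emph{centered
non-backtracking operator} acts on $\Omega^k$ by
\[
(WF)_i=\overline A_i\sum_{j\neq i}F_j .
\]
Taking absolute row sums gives $\|A_i\|,\|\overline A_i\|\leq2d$, so
$\|W\|\leq2dk$. The next lemma is a form of the Ihara-Bass formula \cite{Bas92}.

\begin{lem}\label{lem:ihara}
Fix $\Lambda\geq\rho$. Suppose that $\ell\to\infty$, $(2dk)^\ell=O(\sqrt n)$ and
$\|W^\ell\|=O(\Lambda^\ell)$. Then every $\lambda\in\Spec_0X\setminus\Sigma_{d,k}$
satisfies $|\lambda-(k+d-1)|\leq\Lambda+\rho^2/\Lambda+o(1)$.
\end{lem}

\begin{proof}
Define $W_0$ as $W$, with $A_i$ in place of $\overline A_i$. Both operators
preserve $Z^k$, and $\overline A_i=A_i+dp\cdot\Id$ on $Z$. Hence on $Z^k$ we have
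$\|W_0^\ell-W^\ell\|=O(\ell(2dk)^\ell/n)=o(1)$, and the eigenvalues of $W_0$ on $Z^k$
have modulus at most $\Lambda+o(1)$.

Let $\Delta_Xf=\lambda f$ with $0\neq f\in Z$ and $\lambda\notin\Sigma_{d,k}$. Write
$k+d-1-\lambda=\theta+\rho^2/\theta$ with $\theta$ real and $|\theta|>\rho$, and put
$F_i=(\theta A_i-d)f$. Then
\[
\sum_iF_i=\left(\theta(k-\lambda)-kd\right)f=(\theta+1)(\theta-d)f .
\]
This is nonzero: $|\theta|>1$, and $\theta=d>\rho$ would give $\lambda=0$ and
$k\leq d$. The boundaries of the cells of $S'_i$ are orthogonal and have squared
norm $d+1$, so $A_i^2=(1-d)A_i+d$. Therefore
\[
(W_0F)_i=\theta A_i(\theta-d+1-A_i)f=\theta F_i ,
\]
and $|\theta|\leq\Lambda+o(1)$.
\end{proof}

\begin{defn}
A \emph{path} of length $r$ consists of faces $\sigma_0,\ldots,\sigma_r$ and colors
$i_1,\ldots,i_r$, such that $i_t\neq i_{t+1}$ and each
$\tau_t=\sigma_{t-1}\cup\sigma_t$ is a cell. Step $t$ adds a vertex $x_t$ and drops
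a vertex $y_t$. The path is \emph{self-avoiding} if it has $d+r$ distinct vertices.

A \emph{walk} is defined in the same way, except that each step is marked as
\emph{real} or \emph{virtual}, and \emph{idle} steps, with $\sigma_t=\sigma_{t-1}$,
are allowed as a third type. Its \emph{weight} is $p^{v}$, where $v$ is the number
of virtual steps. It is an \emph{$S'$-walk} if $\tau_t\in S'_{i_t}$ at each real
step, and no cell of $S'_{i_t}$ contains $\sigma_t$ at each idle step.
\end{defn}

The entry of $W^b$ at $((i,\sigma),(j,\sigma'))$ is a signed sum of the weights of
all $S'$-walks of length $b$ from $\sigma$ to $\sigma'$ with $i_1=i$ and $i_b\neq j$.
The sign depends only on the walk. A self-avoiding walk has no idle steps.

\subsection{Explorations}\label{sub:explore}

We now fix the random model. Let $m\geq d+1$ be a constant, and put $K=(2d+1)km$.
For each color $i$ fix an $m$-design $D_i^0$, and a Steiner system $S_i^0$ which
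\emph{refines} it, meaning that each of its cells lies in a block. Let
$\pi_1,\ldots,\pi_k$ be independent uniform permutations of $V$, and set
\[
D_i=\pi_i^{-1}(D_i^0),\qquad S_i=\pi_i^{-1}(S_i^0),\qquad S=(S_1,\ldots,S_k).
\]
We call $\pi_i(v)$ the \emph{$i$-label} of $v$, and a cell contained in a block of
$D_i$ an \emph{$i$-cell}. From now on the cell of a real step of color $i$ is always
an $i$-cell. A \emph{cycle} is a path of length $r\geq2$ with $\sigma_r=\sigma_0$ and
$i_r\neq i_1$, in which each $\tau_t$ is an $i_t$-cell; its steps are regarded as
real. All estimates are uniform in the $D_i^0$ and $S_i^0$. By conditioning, it is
therefore enough to prove Theorem \ref{thm:random} in this model, with $m=d+1$.

The following bookkeeping replaces the count of coincidences of Broder and Shamir
\cite{BS87}. A \emph{scheme} is a list of $N$ instructions, and a
\emph{realization} of it is a sequence of vertices $v_1,\ldots,v_N$, which are said
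to be \emph{exposed} in this order. Instruction $t$ is of one of three kinds:
\begin{itemize}
\item a \emph{root}, for which $v_t$ is arbitrary;
\item a \emph{free} instruction, for which $v_t$ is again arbitrary;
\item an instruction \emph{of color $i$}, which specifies $t_1,\ldots,t_d<t$ and
requires $\{v_{t_1},\ldots,v_{t_d},v_t\}$ to be an $i$-cell.
\end{itemize}
The weight of a realization is $p^v$, where $v$ is the number of free instructions.
Its vertices are ordered by first appearance. A vertex which first appears at an
instruction of color $i$ is \emph{born in color $i$}.

\begin{defn}
A \emph{surprise} in a realization is either a free instruction whose vertex has
appeared before, or a pair $(z,j)$ such that the vertex $z$ was not born in color
$j$, but forms a $j$-cell with $d$ earlier vertices.
\end{defn}

A single surprise may account for many cells, and further cells may appear without
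any surprise.

\begin{lem}\label{lem:surprise}
For a scheme of length $N=O(\log n)$ with $r$ roots, and for fixed $g$, the expected
total weight of the realizations with at least $g$ surprises is at most
$m^Nn^{r-g+o(1)}$.
\end{lem}

\begin{proof}
Run the scheme at random. At a root or a free instruction choose a uniform vertex.
At an instruction of color $i$ choose uniformly one of the $m-d$ allowed vertices,
and abort if $v_{t_1},\ldots,v_{t_d}$ are not distinct. The weight of a realization
is at most $2m^Nn^r$ times its probability, so it suffices to show that $g$ surprises
occur with probability at most $n^{-g+o(1)}$.

Reveal all $k$ labels of a vertex when it appears. Given the permutations, the
probability of $v_1,\ldots,v_{t-1}$ depends only on the labels of these vertices.
Given the history, the $\pi_j$ are thus independent, and uniform subject to the
revealed labels. An instruction of color $i$ consults only $\pi_i$. Hence, given
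that $v_t=z$ is new, the labels of $z$ in the colors in which it is not born are
independent, and each is uniform among the unused ones. At most $mN^d$ values of
$\pi_j(z)$ make $(z,j)$ a surprise. A free instruction gives an old vertex with
probability at most $N/n$. So any $g$ given surprises, out of $(k+1)N$ potential
ones, occur with probability at most $(mN^d/(n-N))^g$.
\end{proof}

To \emph{explore} a walk whose first face is already exposed, we expose
$x_1,x_2,\ldots$ in turn. A virtual step uses a free instruction, a real step uses
an instruction of color $i_t$ applied to $\sigma_{t-1}$, and an idle step uses none.
A step is \emph{fresh} if it exposes a new vertex.

\begin{cor}\label{cor:surprise}
Consider tuples of boundedly many walks, of total length $\ell=O(\log n)$. Explore
them using $r=O(1)$ roots, with $O(\sqrt{\log n})$ additional colored instructions
inserted anywhere. The expected total weight of the tuples for which some such
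exploration has at least $g$ surprises is at most $K^\ell n^{r-g+o(1)}$.
\end{cor}

\begin{proof}
Record the color and type of each step, and which of the $d$ current vertices it
drops. There are at most $((2d+1)k)^\ell$ records, and $n^{o(1)}$ choices for the
other instructions. These data determine the scheme, and together with the
realization they determine the walks. Now apply Lemma \ref{lem:surprise}.
\end{proof}

Surprises will come from three sources.

\begin{lem}\label{lem:sources}\leavevmode
\begin{enumerate}
\item If step $t$ of a walk is fresh, and the next instruction is that of step
$t+1$, which is not fresh, then this instruction or the pair $(x_t,i_{t+1})$ is a
surprise.
\item If all vertices of a cycle are exposed and $z$ is the last of them, then some
$(z,j)$ is a surprise.
\item Suppose we are given $2g-1$ fresh steps $t$, each directly preceded by a fresh
step $t-1$. Then we can choose $g$ of them so that exposing their vertices $x_t$ in
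advance creates $g$ surprises. Other vertices may be exposed in advance too, as long
as they are not among the $x_{t-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{(1)} If step $t+1$ is virtual, its instruction is a surprise. If it is real,
then $x_t$ is the last vertex of $\tau_{t+1}$, and $i_{t+1}\neq i_t$.
\emph{(2)} The vertex $z$ lies in a face of the cycle, hence in two of its cells
which have different colors.
\emph{(3)} Choose $g$ of the steps, no two of them consecutive, and apply (1) to
each step $t-1$.
\end{proof}

\section{Self-avoiding walks}\label{sec:self-avoiding}

Let $E_b$ be the matrix obtained from the walk expansion of $W^b$, for the systems
$S$, by keeping only the self-avoiding walks. In this section we bound its norm.

For a Steiner system $S^0$ define $\kappa:V^{d+1}\to\mathbb{R}$ by
$\kappa(v_0,\ldots,v_d)=\one_{\{v_0,\ldots,v_d\}\in S^0}-p$ if the $v_a$ are distinct,
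and by zero otherwise. This function is symmetric, and for all $v_1,\ldots,v_d$
\begin{equation}\label{eq:kappa}
\sum_{v}\kappa(v,v_1,\ldots,v_d)=0,\qquad\sum_{v}|\kappa(v,v_1,\ldots,v_d)|\leq2 .
\end{equation}

\begin{defn}
A Steiner system is \emph{$\delta$-mixing} if for each $\eta\in V^{d-3}$ the matrix
$\kappa(\eta,x,x',y,y')$, with rows $(x,x')$ and columns $(y,y')$, has norm at most
$\delta n$. For $d\leq2$ the condition is empty.
\end{defn}

\begin{prop}\label{prop:SA}
Assume that
\[
\text{\emph{(a)} }\rho\geq2d^2,\qquad\text{or}\qquad
\text{\emph{(b)} the systems $S_i^0$ are $o(1)$-mixing.}
\]
Then for fixed $\varepsilon,a>0$ and any $b\leq\log n$, we have
$\|E_b\|\leq n^\varepsilon\rho^b$ with probability $1-O(n^{-a})$.
\end{prop}

\subsection{Paths in small sets}

\begin{defn}
A set $U\subset V$ is \emph{$g$-tame} if for each $Y\subset U$ with $|Y|<d$ there are
a linear order on $U\setminus Y$ and a set $F\subset U\setminus Y$ of size at most $g$
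with the following property. For each $z\notin F$ there is at most one color $i$ such
that $z$ is the last vertex of $\tau\setminus Y$ for some $\tau\in S_i$ with
$\tau\subset U$.
\end{defn}

Subsets of $g$-tame sets are $g$-tame. The vertex set $U$ of a realization is
$g$-tame provided that, for each such $Y$, exposing $Y$ in advance by roots results
in at most $g$ surprises. Indeed, take the order of appearance, and let $F$ consist
of the vertices $z\notin Y$ which belong to a surprise $(z,j)$.

\begin{lem}\label{lem:few-paths}
If $U$ is $g$-tame and $|U|=O(\log n)$, then there are $(\log n)^{O(1)}$
self-avoiding paths with $\tau_t\in S_{i_t}$ and $\tau_t\subset U$ for all $t$.
\end{lem}

\begin{proof}
We bound the number of such paths all of whose faces contain a given set $Y$, by
downward induction on $|Y|$. For $|Y|=d$ there is only the path of length zero. Let
$|Y|<d$, and take the order and the set $F$ given by tameness.

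Since the path is self-avoiding, at most $2g$ steps add or drop a vertex of $F$.
Deleting these steps leaves at most $2g+1$ subpaths, along each of which
$\sigma_t\cap F$ is constant. The subpaths and the colors of the deleted steps
determine the path, so it is enough to count subpaths. Those whose faces all contain
some $z\in F$ are counted by the induction hypothesis for $Y\cup\{z\}$.

Consider a subpath which avoids $F$, and let $z_t$ be the last vertex of
$\tau_t\setminus Y$. This vertex determines the color $i_t$, so $z_t\neq z_{t+1}$. If
$z_t\neq y_t$, then $z_t$ is the last vertex of $\sigma_t\setminus Y$, which forces
$z_{t+1}=x_{t+1}\neq y_{t+1}$. Thus the subpath consists of steps with $z_t=y_t$,
then at most one other step, and then steps with $z_t=x_t$.

A step with $z_t=y_t$ is determined by $\sigma_{t-1}$. Indeed, $z_t$ is the last vertex
of $\sigma_{t-1}\setminus Y$, it determines $i_t$, and $\tau_t$ is the only cell of
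$S_{i_t}$ containing $\sigma_{t-1}$. In the same way, a step with $z_t=x_t$ is
determined by $\sigma_t$. The subpath is therefore determined by its two end faces,
the lengths of its three parts, and one color.
\end{proof}

\subsection{Cancellation}

Fix $q\geq1$. A \emph{chain} $\Gamma$ is a sequence of $2q$ self-avoiding paths of
length $b$, each starting at the face where the previous one ends. Put
\[
\kappa(\Gamma)=\prod\left(\one_{\tau_t\in S_{i_t}}-p\right),\qquad
w(\Gamma)=\prod\left(\one_{\tau_t\in S_{i_t}}+p\right),
\]
the products being over all steps of all the paths. A step is \emph{lonely} if its
vertex $x_t$ lies on no other path of $\Gamma$. A lonely step is \emph{private} if
$x_t$ lies in the cell of no other step of color $i_t$.

\begin{lem}\label{lem:cancel}
For every $a$ there is $g'$ such that the following holds for each fixed $c>0$ and
large $n$. Let $J$ be an interval of lonely steps in one path of $\Gamma$. If $J$
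contains $g'$ private steps, or if \emph{(b)} holds and $|J|\geq c\log n$, then
$|\E\kappa(\Gamma)|\leq n^{-a}\,\E w(\Gamma)$.
\end{lem}

\begin{proof}
Write $J=\{t_0+1,\ldots,t_1\}$. Let $U$ be the vertex set of $\Gamma$, and
$L=\{x_t:t\in J\}\setminus\sigma_{t_1}$. The vertices of $L$ lie only in cells of
steps from $J$. Choose a color $j$ which occurs in at least a $1/k$ fraction of the
private steps of $J$ in the first case, and of all steps of $J$ in the second. Let
$u_1<\cdots<u_r$ be the steps of color $j$ in $J$, and put
\[
\Phi=\prod_{\alpha=1}^r\phi_\alpha,\qquad\phi_\alpha=n\,\kappa(\pi_j(\tau_{u_\alpha})),
\]
where $\kappa$ is the function of $S_j^0$. Condition on the other permutations and on
the $j$-labels of $U\setminus L$. This fixes all other factors of $\kappa(\Gamma)$.
Each factor of $w(\Gamma)$ is at least $1/n$, so it suffices to show that the
conditional expectation of $\Phi$ is at most $n^{-a}$ in absolute value.

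Let the labels of $L$ be independent and uniform instead, and let $\nu$ be the number
of pairs in $U$ with equal labels. We have $\nu=0$ with probability $1-o(1)$, so it is
enough to prove $\E[\Phi\one_{\nu=0}]=o(n^{-a})$. Fix an integer $s>a+d+1$, and put
$h=(2s+1)^2$. By the Bonferroni inequalities,
\begin{equation}\label{eq:bonferroni}
\left|\E[\Phi\one_{\nu=0}]\right|\leq
\sum_{e<h}\left|\E\left[\Phi\tbinom{\nu}{e}\right]\right|
+\E\left[|\Phi|\tbinom{\nu}{h}\right].
\end{equation}

\emph{The last term.} It is at most $n^{o(1)}\E[|\Phi|\one_{\nu\geq h}]$. At the cost of
a factor $n^d$, we may take the labels of all the $x_t$, $t\in J$, to be independent
and uniform. Say that $t\in J$ \emph{repeats} if $x_t$ has the label of an earlier
$x_{t'}$, $t'\in J$, or of a vertex whose label is still fixed. If $\nu\geq h$, then at
least $2s+1$ steps repeat. So there is a set $P\subset J$ of $s$ repeating steps, no two
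consecutive, and none equal to $t_0+1$.

Fix $P$, and integrate out the labels from the last step to the first. By
\eqref{eq:kappa}, a step outside $P$ contributes a factor of at most $2$. A step in $P$
of color other than $j$ contributes at most $|U|/n$. For $t\in P$ of color $j$,
integrate over $x_t$ and $x_{t-1}$ together; step $t-1$ is not of color $j$. If the two
labels agree, then $\kappa$ vanishes. Otherwise the label of $x_t$ is one of at most
$|U|$ values which do not depend on that of $x_{t-1}$, and \eqref{eq:kappa}, applied
to $x_{t-1}$, gives a factor of at most $2|U|/n$. As $2^{|J|}\leq n$, the last term of
\eqref{eq:bonferroni} is at most $n^{d+1-s+o(1)}=o(n^{-a})$.

\emph{The other terms.} Each $\binom\nu e$ is a sum of $n^{o(1)}$ indicators, each
depending on at most $2h$ labels. Fix these labels as well, and let $L'\subset L$ be
the set of vertices whose labels remain random. It suffices to show that
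$|\E\Phi|\leq n^{-a-1}$. In the first case take $g'>k(2h+d)$. Then some private step of
color $j$ has $x_t\in L'$, and $\E\Phi=0$ by \eqref{eq:kappa}.

In the second case let $G_0=1$, and let $G_\alpha$ be the average of
$G_{\alpha-1}\phi_\alpha$ over the labels of those vertices of $L'$ which lie in none of
$\tau_{u_{\alpha+1}},\ldots,\tau_{u_r}$. Then $G_r=\E\Phi$, and
$\|G_\alpha\|_2\leq n\|G_{\alpha-1}\|_2$ for all $\alpha$. Call $u=u_\alpha$ \emph{good} if
$u\pm1\in J$ and $x_{u-1},x_u,y_u,y_{u+1}\in L'$. All but $O(1)$ of the $u_\alpha$ are
good.

Let $u$ be good. These four vertices lie in $\tau_u$, and the steps $u\pm1$ are not of
color $j$. Hence $G_{\alpha-1}$ does not depend on the labels of $x_{u-1},x_u$, while
those of $y_u,y_{u+1}$ are averaged in passing to $G_\alpha$. If the two pairs
intersect, as they must when $d\leq2$, then $G_\alpha=0$ by \eqref{eq:kappa}. If not,
then $\delta$-mixing, applied with all other labels fixed, gives
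$\|G_\alpha\|_2\leq\delta\|G_{\alpha-1}\|_2$. Altogether
$|\E\Phi|\leq n^{O(1)}\delta^{\,r-O(1)}$. This is smaller than any power of $n$, since
$\delta=o(1)$ and $r\geq(c/k)\log n$.
\end{proof}

\subsection{The trace bound}

\begin{proof}[Proof of Proposition \ref{prop:SA}]
By Markov's inequality it suffices to prove, for each fixed $q$, that
\begin{equation}\label{eq:moment}
\E\|E_b\|^{2q}\leq n^{d+1+o(1)}\rho^{2qb}.
\end{equation}
Expand $\tr(E_bE_b^T)^q$, group the walks by their underlying paths, and reverse every
second path. This gives
\[
\E\|E_b\|^{2q}\leq k^{2q}\sum_\Gamma|\E\kappa(\Gamma)| .
\]
A \emph{marked chain} is a chain whose paths are marked so as to become $S$-walks. The
total weight of the markings of $\Gamma$ is $w(\Gamma)\geq|\kappa(\Gamma)|$, and
$\sum_\Gamma w(\Gamma)\leq n^dK^{2qb}\leq n^{a'}$ for a constant $a'$.

We use two kinds of explorations of a marked chain. The first explores its paths in
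order, after exposing by roots a set $Y$ of fewer than $d$ vertices and the initial
face. The second exposes the first face of each path by roots, just before that path
is explored, and leaves one chosen path to the end. By Corollary \ref{cor:surprise}
there is a constant $g$ such that the marked chains with more than $g$ surprises in
one of these explorations have expected total weight $o(1)$. Call the other marked
chains \emph{typical}.

From now on, ``fresh'' refers to the first kind of exploration with $Y=\varnothing$.
Lonely steps are fresh. In the second kind, the steps of the chosen path which expose
a new vertex are exactly its lonely steps. By Lemma \ref{lem:sources}(1), a typical
marked chain thus has the following properties.
\begin{itemize}
\item Its vertex set is $g$-tame.
\item In each path, the fresh steps form at most $g+1$ intervals, and so do the lonely
steps.
\item In each path, at most $g$ virtual steps are not lonely.
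\end{itemize}

Choose $c>0$ with $K^{2q(g+1)c\log n}\leq n$, and apply Lemma \ref{lem:cancel} with the
exponent $a'$. The chains to which it applies contribute at most $1$ to
$\sum_\Gamma|\E\kappa(\Gamma)|$. It remains to bound the total weight of the typical
markings of the other chains, and we do this for every outcome of the permutations.

In case (b), such a chain has at most $2q(g+1)c\log n$ lonely steps. In case (a), each
of its lonely intervals has fewer than $g'$ private steps. We claim that a lonely
interval without private steps uses at most $d$ colors. Let it end at step $u$, and
take the last step $t$ of each color in it. As $t$ is not private, $x_t\in\sigma_u$.
These vertices are distinct, which proves the claim.

We can therefore cut the chain into $O(1)$ intervals of the types listed below. There
are $(\log n)^{O(1)}$ choices for their positions and types. Fix one, choose the
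initial face in at most $n^d$ ways, and sum over the intervals in order. Given what
precedes it, the total weight of the possibilities for an interval of length $r$ is
bounded as follows.
\begin{enumerate}
\item A single arbitrary step: at most $K$.
\item Real steps which are not fresh: $(\log n)^{O(1)}$, by Lemma \ref{lem:few-paths}
applied to the set of vertices exposed so far.
\item Real steps which are fresh but not lonely: at most
$dk\,(d(k-1))^{r-1}\leq2\rho^{2r}$.
\item In case (a), lonely steps with at most $d$ colors: at most
$k^d(2d^2)^r\leq k^d\rho^r$. In case (b), arbitrary lonely steps: at most $K^r$, and
the product of these factors is at most $n$.
\end{enumerate}
If there are $f$ steps of the third type and $f'$ of the fourth, the total is at most
$n^{d+1+o(1)}\rho^{2f+f'}$. The vertices $x_t$ of these $f+f'$ steps are distinct, and
those of the third type lie on at least two paths. Each path has $b+d$ vertices, so
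$2f+f'\leq2q(b+d)$. This proves \eqref{eq:moment}.
\end{proof}

\section{Tangles}\label{sec:tangles}

In this section $d\geq2$. The \emph{block} of a real or idle step $t$ is the block of
$D_{i_t}$ which contains $\sigma_{t-1}$. Blocks of different colors are regarded as
different. Given $R\geq2$, a block is \emph{damaged} if it is the block of a step in a
cycle of length at most $R$, and a real or idle step is damaged if its block is.

\subsection{Mixing systems and large girth}

We begin with the two ingredients which are needed only for Theorem \ref{thm:exist}.

\begin{lem}\label{lem:mixing}
Suppose that there is a Steiner system on $m$ vertices. For every $\delta>0$ and
infinitely many $n$, there is a $\delta$-mixing Steiner system on $n$ vertices which
refines an $m$-design.
\end{lem}

\begin{proof}
Take an $m$-design on $m'$ vertices, with $m'$ large, and place a Steiner system on
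each of its blocks. Next take an $m'$-design on $n$ vertices, and place on each of its
blocks an independent, uniformly relabeled copy of this structure. The result is a
Steiner system which refines an $m$-design. For $d=2$ we are done, so let $d\geq3$.

Fix a set $\eta$ of $d-3$ vertices. The $m'$-blocks containing $\eta$ give sets
$B\subset V\setminus\eta$ of size $u=m'-d+3\geq4$. Each triple lies in exactly one of
them, and each pair in exactly $r\leq n/(u-2)$ of them. Index matrices by ordered
pairs of distinct vertices outside $\eta$. The matrix to be bounded is $C-pN$, where
$N$ indicates that $x,x',y,y'$ are distinct, and $C$ that they form with $\eta$ a cell
of the system. It is symmetric, and by \eqref{eq:kappa} it annihilates functions of
one coordinate. So it suffices to bound its quadratic form on unit vectors $f$ all of
whose row sums and column sums vanish. For these, $(Nf)(x,x')=f(x,x')+f(x',x)$, and
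$pN$ contributes $O(1/n)$.

Let $\one_B$ indicate the pairs inside $B$. Then
$(u-3)\,\E C=\sum_B\one_B\one_B^T-N'$, where $N'$ accounts for intersecting pairs. The
matrix $N'$ is symmetric and nonnegative, with row sums at most $4ur\leq8n$. By
Cauchy-Schwarz,
\[
\sum_B\langle\one_B,f\rangle^2\leq u\sum_x\sum_{B\ni x}\Big(\sum_{x'\in B}f(x,x')\Big)^2
=u(r-1)+u\sum_x\Big(\sum_{x'}f(x,x')\Big)^2\leq2n .
\]
Hence $|\langle(\E C)f,f\rangle|\leq10n/(u-3)$.

Finally, $C-\E C$ is a sum of independent centered symmetric matrices $C_B$, with
$\|C_B\|\leq u^2$ and $\|\sum_B\E C_B^2\|\leq u^4r$. The matrix Bernstein inequality
\cite[Theorem 1.4]{Tro12} gives
\[
\mathbb{P}\left(\|C-\E C\|\geq t\right)\leq2n^2\exp\left(-\frac{t^2/2}{u^4r+u^2t/3}\right).
\]
Take $t=n^{2/3}$ and a union bound over $\eta$. The system is a.a.s.\
$\frac{11}{m'-d}$-mixing.
\end{proof}

\begin{lem}\label{lem:repair}
Let $R=\lfloor\sqrt{\log n}\rfloor$. Suppose that $m-d>\binom{d^2+6d}{d+1}$. Then a.a.s.\
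there are Steiner systems $S'_i$, refining $D_i$ and agreeing with $S_i$ in all
undamaged blocks, whose union as a multiset has girth greater than $R$. In particular
the $S'_i$ are disjoint.
\end{lem}

\begin{proof}
By Corollary \ref{cor:surprise}, a.a.s.\ no exploration which consists of $d$ roots
forming a face and $O(R)$ colored instructions has more than $d$ surprises. Assume this.
For a block $B$ of color $i$, let $U_B$ be the union of the cells of all steps with
block $B$, in all cycles of length at most $R$. We claim that $|U_B|\leq d^2+6d$.

Expose a face $\sigma\subset B$ by roots. Any other vertex of $B$ can then be exposed by
an instruction of color $i$. As long as some vertex of $U_B$ is not exposed, take a
cycle and a cell which witness that it lies in $U_B$. Expose this cell, and explore the
cycle starting from it. By Lemma \ref{lem:sources}(2) each round creates a new
surprise, so there are at most $d$ rounds.

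At the end all of $U_B$ is exposed. The roots and the initial cells account for at most
$d+d(d+1)$ vertices. The other vertices come from fresh steps, which form at most $2d$
intervals by Lemma \ref{lem:sources}(1). Among the fresh steps which are not first in
their interval, at most $2d$ have $x_t\in B$. Otherwise we could expose $d+1$ of these
vertices right after $\sigma$, and get $d+1$ surprises from Lemma
\ref{lem:sources}(3). This proves the claim.

The cells of $S_i$ in $B$ form a Steiner system on $B$. If it is relabeled uniformly,
the expected number of its cells inside $U_B$ is $\binom{|U_B|}{d+1}/(m-d)<1$. So in
each damaged block we can replace it by a system with no cell inside $U_B$. Let $S'_i$
be the result. A cycle in the incidence graph with at most $R$ cells would be a cycle
in the sense of \S\ref{sub:explore}. Each of its cells would lie in the set $U_B$ of its
block, which is impossible.
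\end{proof}

\subsection{Tangled walks}

We treat two settings together.
\begin{description}
\item[Setting I.] Here $m=d+1$, $R=2$ and $\mu=10d^2$. Either $S'_i=S_i$ for all $i$, or
$S'_i=S_i\setminus\bigcup_{j<i}S_j$ for all $i$.
\item[Setting II.] Here $m$, $R$ and $S'$ are as in Lemma \ref{lem:repair}, and $\mu=1$.
\end{description}
In Setting I the damaged blocks are the cells which lie in more than one system. Thus,
in both settings, $S'_i$ agrees with $S_i$ in undamaged blocks, and idle steps of
$S'$-walks are damaged.

Let $W$ be the operator of $S'$, and put $Q_b=W^b-E_b$. A \emph{bad window} is a walk of
length $b$ which is an $S'$-walk or a self-avoiding $S$-walk, and which either fails to
be self-avoiding or has a damaged step. All other walks cancel in $Q_b$. Fix $M$, and
call a walk \emph{tangled} if it is a concatenation of $M$ bad windows. Let
$H(\sigma,\sigma')$ be the total weight of the tangled walks from $\sigma$ to $\sigma'$.
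Each of the $k^2$ blocks of the matrix $Q_b^M$ is dominated entrywise by $H$, so
\begin{equation}\label{eq:QH}
\|Q_b^M\|\leq k\|H\| .
\end{equation}

\begin{prop}\label{prop:tangle}
Let $\ell=Mb$ satisfy $K^\ell\leq\sqrt n$. In both settings, a.a.s.\
$\|H\|\leq\mu^{\ell}K^{(2d+2)b}n^{o(1)}$.
\end{prop}

\begin{proof}
Explore a tangled walk from its first face, exposed by roots, with one modification. If
step $t$ is fresh and step $t+1$ is damaged, make a \emph{detour} between them: expose
all vertices of the block $B$ of step $t+1$, and then explore a cycle of length at most
$R$ which has a step with block $B$. Step $t+1$ is then not fresh.

We claim that each fresh step $t$ which is followed by a non-fresh step creates a new
surprise. If there is no detour, this is Lemma \ref{lem:sources}(1). Suppose there is
one. If the cycle contains $x_t$ or a later vertex, apply Lemma \ref{lem:sources}(2).
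If not, then $B$ contains $d+1$ vertices earlier than $x_t$. As $x_t\in B$, the pair
$(x_t,i_{t+1})$ is a surprise. In particular $d+1$ detours create $d+1$ surprises, and
we make no further detours after that many.

\emph{Discarding walks.} Let $U$ be the set of exposed vertices. We discard the walk
if one of the following holds.
\begin{enumerate}
\item There are more than $d$ surprises.
\item The set $U$ is not $2d$-tame.
\item We are in Setting I, and for some face $\sigma$ there are more than $8d+1$
vertices $y\in U$ with $\sigma\cup\{y\}\in\bigcup_iS_i$.
\end{enumerate}
In each case some exploration has more surprises than roots. This is clear for (1) and
(2). Suppose that (3) holds and (1) does not. There are $d$ roots, at most $d$ detours
with at most one new vertex each, and at most $d+1$ intervals of fresh steps. Also, at
most $d$ fresh steps have their vertex in $\sigma$. So at least $4d+1$ of the vertices
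$y$ have the form $x_t$, where steps $t-1$ and $t$ are fresh and $x_{t-1}\notin\sigma$.
Expose $\sigma$ in advance by $d$ more roots, followed by $2d+1$ of these vertices by
colored instructions. Lemma \ref{lem:sources}(3) gives $2d+1$ surprises, with $2d$ roots.

The reversal of a tangled walk is tangled, and we also discard a walk when its reversal
satisfies one of (1)--(3). By Corollary \ref{cor:surprise} the discarded walks have
expected total weight at most $K^\ell n^{-1+o(1)}=o(1)$, so a.a.s.\ they contribute at
most $1$ to $\|H\|$. The remaining walks form a symmetric nonnegative matrix, and it
suffices to bound its row sums.

\emph{Counting the remaining walks.} The fresh steps form at most $d+1$ intervals. Such
an interval is self-avoiding, and only its first step can be damaged. Its other steps
therefore contain no whole window, and its length is less than $2b$. There are at most
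$d$ detours, and at most $d$ virtual steps which are not fresh. The other steps are
real or idle, and expose no new vertex. They form $O(1)$ \emph{stretches}, each inside a
single window and not interrupted by a detour.

There are $(\log n)^{O(1)}$ choices for the positions of all these parts, and we sum over
the parts in order. The fresh and virtual steps contribute a factor
$O(K^{(2d+2)b})$, and the detours $K^{O(R)}=n^{o(1)}$. It remains to show that a stretch
of length $r$ can be chosen in at most $\mu^rn^{o(1)}$ ways, given the set $U'\subset U$
exposed before it. All of its cells lie in $U'$.

In Setting I, consider the $k$ vertices which complete a face $\sigma$ to a cell of
$S_1,\ldots,S_k$. If they are exposed right after $\sigma$, each repetition among them is
a surprise. So a.a.s.\ there are at most $d$ repetitions, for every $\sigma$. By (3), at
most $9d+1$ colors then have their cell at $\sigma$ inside $U'$, and at most $d$ colors
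allow an idle step at $\sigma$. Each step has at most $d(9d+1)+d\leq\mu$ possibilities.

In Setting II there are no idle steps. The stretch is either a self-avoiding path in
$S$, or a path in $S'$. Lemma \ref{lem:few-paths} counts the former. For the latter, the
girth exceeds $R$, so two faces are joined by at most one path of length at most $R/2$.
The stretch is thus determined by every $\lfloor R/2\rfloor$-th face and the last one,
which leaves $|U'|^{O(1+\ell/R)}=n^{o(1)}$ possibilities.
\end{proof}

\subsection{Proofs of the main theorems}\label{sub:proofs}

So far we have controlled a single self-avoiding window, and a long sequence of bad
windows. The next lemma shows that these two extremes are enough. It is deterministic.

\begin{lem}\label{lem:scales}
Fix $\varepsilon>0$, $\Lambda\geq1$ and integers $M\geq2$ and $h$ with
$(1-\frac1M)^h\log K\leq\varepsilon$. Let $b_j=M^jb_0$. If
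\[
\|E_{b_j}\|\leq\Lambda^{b_j}\quad\text{and}\quad\|Q_{b_j}^M\|\leq\Lambda^{Mb_j}
\qquad(0\leq j<h),
\]
then $\|W^{b_h}\|=O\left((\Lambda e^{\varepsilon})^{b_h}\right)$.
\end{lem}

\begin{proof}
Put $a_j=\max(1,\|W^{b_j}\|/\Lambda^{b_j})$. For $b=b_j$ we have
$\|Q_b\|\leq2a_j\Lambda^b$ and
\[
W^{Mb}=Q_b^M+\sum_{r=0}^{M-1}Q_b^{\,r}\,E_b\,W^{(M-1-r)b}.
\]
Hence $a_{j+1}\leq2^Ma_j^{M-1}$. As $a_0\leq K^{b_0}$, we obtain
$a_h=O(K^{b_0(M-1)^h})=O(e^{\varepsilon b_h})$.
\end{proof}

Given $\varepsilon>0$, we apply this with the following parameters. Choose $M\geq2$ with
$K^{2d+2}\leq e^{\varepsilon M}$, then $h$ as in the lemma, and put
\[
b_0=\left\lfloor\frac{\log n}{2M^h\log K}\right\rfloor .
\]
Then each $b_j$ is of order $\log n$, and $K^{b_h}\leq\sqrt n$. By \eqref{eq:QH} and
Proposition \ref{prop:tangle}, a.a.s.
\begin{equation}\label{eq:Q}
\|Q_{b_j}^M\|\leq(\mu e^{2\varepsilon})^{Mb_j}\qquad(0\leq j<h).
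\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Work in Setting I. The two choices of $S'$ give the union as a multiset and as a set.
Since $k>100d^3$, we have $\rho\geq10d^2=\mu$. By Proposition \ref{prop:SA}(a) and
\eqref{eq:Q}, the hypotheses of Lemma \ref{lem:scales} hold a.a.s.\ with
$\Lambda=\rho e^{2\varepsilon}$. By Lemma \ref{lem:ihara}, a.a.s.\ every
$\lambda\in\Spec_0X$ satisfies
\[
|\lambda-(k+d-1)|\leq2\rho\cosh(3\varepsilon)+o(1).
\]
As $\varepsilon$ is arbitrary, $\Spec_0X$ a.a.s.\ lies within $o(1)$ of $\Sigma_{d,k}$.

Conversely, if there is a cycle within a fixed distance of a face, then by Lemma
\ref{lem:sources}(2) some bounded exploration from this face has a surprise. The
expected number of such faces is at most $n^{d-1+o(1)}$. Hence Lemma \ref{lem:AB}
applies a.a.s.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Fix $m$ as in Lemma \ref{lem:repair} for which there is a Steiner system on $m$
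vertices. By Lemma \ref{lem:mixing}, along a sequence of values of $n$ there are
$o(1)$-mixing Steiner systems $S_i^0$ which refine $m$-designs $D_i^0$. Work in Setting
II, and let $X=\bigcup_iS'_i$. This is a.a.s.\ a $k$-regular simplicial complex of
girth greater than $R$.

We treat $X$ and its links at once. Let $1\leq e\leq d$ and $|Y|=d-e$. The links of $Y$
in the $S_i$ and the $S'_i$ are $e$-dimensional Steiner systems on $V\setminus Y$. Let
$W^Y$, $E_b^Y$ and $Q_b^Y$ be the associated operators, and note that $p$ is unchanged.

Given the labels of $Y$, the links of the $S_i$ are independent uniform relabelings of
$o(1)$-mixing systems. Apply Proposition \ref{prop:SA}(b) in dimension $e$, with $a=d$,
and take a union bound over $Y$. With $\Lambda=\sqrt{e(k-1)}\exp(2\varepsilon)$, we find
that a.a.s.\ $\|E_{b_j}^Y\|\leq\Lambda^{b_j}$ for all $Y$ and $j<h$.

Walks in the link correspond to walks all of whose faces contain $Y$. So $(Q_b^Y)^M$ is
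dominated by a submatrix of the same matrix $H$, and \eqref{eq:Q} holds for all $Y$,
with $\mu=1$. By Lemmas \ref{lem:scales} and \ref{lem:ihara} in dimension $e$, and since
$\varepsilon$ is arbitrary, a.a.s.\ the nontrivial spectra of all these links lie within
$o(1)$ of $\Sigma_{e,k}$. Each link has girth greater than $R$, and Lemma \ref{lem:AB}
gives the other direction.
\end{proof}

\subsection{Example - a repeated cell}

In Theorem \ref{thm:random} short cycles are not removed, and for small degrees they can
produce outlying eigenvalues.

\begin{prop}\label{prop:outlier}
Let $d+1\leq k\leq d^3/4+1$, and let $X$ be the union, as a multiset, of $k$ independent
permutation invariant Steiner systems. With probability bounded away from zero,
$\max\Spec_0X\geq\max\Sigma_{d,k}+1$.
\end{prop}

\begin{proof}
A given cell lies in $S_i$ with probability $p$. Two distinct cells both lie in it with
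probability at most $(1+o(1))p^2$, since one of them has a vertex outside the other. Thus
$\nu=|S_1\cap\cdots\cap S_{d+1}|$ satisfies $\E\nu\to1/(d+1)!$ and $\E\nu^2=O(1)$, and
$\mathbb{P}(\nu>0)$ is bounded away from zero. If $\tau$ has multiplicity $j\geq d+1$,
then the Rayleigh quotient of $\Delta_X$ at $\partial\tau\in Z$ is
$j(d+1)+k-j\geq k+d+d^2$. On the other hand $2\rho\leq d^2$, so
$\max\Sigma_{d,k}\leq k+d+d^2-1$.
\end{proof}

\section{Open Questions}

\begin{enumerate}
\item For which $k$ does Theorem \ref{thm:random} hold? Inside a cell of multiplicity
$d+1$ a walk has $d^2$ choices at each step, and $d^2>\rho$ exactly when $k\leq d^3$. Is
$k>d^3$ the precise condition for the multiset model? When repeated cells are merged,
the answer may be much smaller.
\item Can the error term in Theorem \ref{thm:exist} be removed? That is, are there
infinitely many $k$-regular complexes with a complete skeleton and
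$\Spec_0X\subset\Sigma_{d,k}$?
\item Does the conclusion of Theorem \ref{thm:random} hold, for all $k\geq d+2$, for a
complex chosen uniformly among all $k$-regular simplicial complexes with a complete
skeleton?
\item Our complexes have bounded degrees only in codimension one. Given $k\geq d+2$ and
$\varepsilon>0$, is there an infinite family of $k$-regular complexes with bounded
vertex degrees, whose nontrivial spectra lie within $\varepsilon$ of $\Sigma_{d,k}$?
\end{enumerate}

\end{document}
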